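\documentclass[a4paper,11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amssymb,mathrsfs,enumitem,hyperref}
\allowdisplaybreaks
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\HH}{\mathbb H}
\newcommand{\x}{\mathbf x}
\newcommand{\E}{\mathcal E}
\newcommand{\XX}{\mathcal X}
\newcommand{\vol}{\mathrm{vol}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Lip}{Lip}
\DeclareMathOperator{\spt}{spt}
\DeclareMathOperator{\conv}{conv}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\title[Bernstein problem under a volume constraint]{The Bernstein problem under a volume constraint for Lipschitz surfaces in the Heisenberg group}
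\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{53C17, 49Q20}
\keywords{Heisenberg group, Bernstein problem, stable surfaces, constant mean curvature, Pansu spheres}

\begin{document}
\begin{abstract}
We classify the complete, two-sided, locally Lipschitz surfaces of the first Heisenberg group that are stable for the sub-Riemannian area under volume-preserving variations. They are the vertical planes, the entire graphs generated by convex solutions of the eikonal equation, and the Pansu spheres. The surfaces are not assumed to be graphs, minimal or embedded, and their singular set is arbitrary. If the mean curvature is not zero, index at most one already forces a Pansu sphere.
\end{abstract}
\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Rigidity theorems for the sub-Riemannian area in the first Heisenberg group $\HH$ depend strongly on the regularity of the surfaces involved. Here we consider surfaces that are locally Lipschitz in the Euclidean sense, and we determine the complete ones that are stable, with or without a volume constraint.

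Let $X$, $Y$ and $Z=[X,Y]$ be the usual left-invariant frame. Graphs in the direction of $X$ are called \emph{intrinsic graphs}, and those in the direction of $Z$ are \emph{$Z$-graphs}. Planes parallel to $Z$ are \emph{vertical}, or intrinsic, planes. The area functional degenerates at \emph{singular points}, where the surface is tangent to both $X$ and $Y$. A surface is \emph{stable} if it minimizes area to second order, and \emph{weakly stable} if it does so under a volume constraint. In the second case its mean curvature is a constant $H$, which need not vanish. Definitions are given in Section~\ref{sec:prel}.

A stable entire intrinsic graph is a vertical plane if it is of class $C^2$ \cite{BSV}, of class $C^1$ \cite{GaR}, or locally Lipschitz. The last result, due to Nicolussi and Serra Cassano \cite[Theorem~1.1]{NS}, is our starting point. Giovannardi and Ritor\'e \cite{GiR} extended it to complete surfaces that are locally Lipschitz intrinsic graphs, also for sub-Finsler areas. Sobolev graphs with an exponentially integrable vertical derivative are treated in \cite{NSV}, and area-minimizing ruled graphs in \cite{Y}. In all these theorems $H=0$ and the surface is ruled by entire lines.

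Singular points and the volume constraint are understood in the class $C^2$. Complete stable $C^2$ surfaces were classified by Hurtado, Ritor\'e and Rosales \cite{HRR}, and compact ones with constant mean curvature by Ritor\'e and Rosales \cite{RR}. Hurtado and Rosales \cite{HR2} then showed that a complete, embedded, weakly stable $C^2$ surface is a plane, a hyperbolic paraboloid or a Pansu sphere. These proofs use that the singular set consists of isolated points and disjoint curves. This fails below $C^2$, where there are many more area minimizers \cite{R,NR}.

To describe the surfaces that occur, let $\rho:\R^2\to\R$ be convex and not affine, with $|\nabla\rho|=1$ almost everywhere. Set $\lambda(\xi)=\sup\{t\ge0:\rho(\xi-t\nabla\rho(\xi))=\rho(\xi)-t\}$, and let $\Delta\rho$ be the pointwise Laplacian. We will see that the equation
\begin{equation}\label{eq:graph}
\Big(\frac x2-\partial_yf,\ \frac y2+\partial_xf\Big)=\Big(\lambda-\frac{\lambda^2}2\Delta\rho\Big)\nabla\rho
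\end{equation}
has a locally Lipschitz solution $f$, unique up to a constant. We call $\{z=f(x,y)\}$ an \emph{eikonal graph}.

\begin{theorem}\label{thm:main}
Let $\Sigma$ be a complete, connected, oriented, locally Lipschitz surface immersed in $\HH$, with constant mean curvature $H$. If $\Sigma$ is weakly stable, then either
\begin{enumerate}[label=(\roman*)]
\item $H=0$ and $\Sigma$ is a vertical plane, or
\item $H=0$ and $\Sigma$ is an eikonal graph, or
\item $H\ne0$ and $\Sigma$ is a Pansu sphere.
\end{enumerate}
\end{theorem}

Nothing can be removed from the list. The surfaces in (i) and (ii) minimize area by Proposition~\ref{prop:ex}, and the weak stability of Pansu spheres is proved in \cite{HR1}. For $H\neq0$ we need less than weak stability.

\begin{theorem}\label{thm:index}
Let $\Sigma$ be a complete, connected, oriented, locally Lipschitz surface immersed in $\HH$, with constant mean curvature $H\ne0$. If the second variation has index at most one on contact vector fields, then $\Sigma$ is a Pansu sphere.
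\end{theorem}

Compactness is part of the conclusion. For intrinsic graphs we obtain the conclusion of \cite[Theorem~1.1]{NS} from volume-preserving variations alone; Remark~\ref{rem:NS} compares the definitions.

\begin{corollary}\label{cor}
A surface as in Theorem~\ref{thm:main} that is locally a Lipschitz intrinsic graph is a vertical plane. A complete stable Lipschitz surface minimizes area.
\end{corollary}

Theorem~\ref{thm:main} is the counterpart of the Euclidean theorems of Barbosa and do Carmo \cite{BdC} and da Silveira \cite{dS}. As in \cite{BSV,NS}, we compute in Lagrangian coordinates. To construct them we view $\Sigma$ locally as a graph along a right-invariant field, where the area is convex; compare \cite{CHY,MV}. The first variation then becomes a Monge--Kantorovich system as in \cite{EG}, and the singular set becomes a cut locus, possibly dense. Its local tree structure has precedents in \cite{ST,CHMY}. We move it by contact variations, for which see \cite{N}, and we control its size by a Gauss--Bonnet inequality on trees. This step adapts Pogorelov's method \cite{Po}, with a power of the cut-off function as in \cite{Ca}. The sphere is finally detected by means of dilations. This idea goes back to \cite{BdC}, and Chen, Kao and Lien \cite{CKL} use it for compact $C^2$ hypersurfaces of $\HH^n$, $n\ge2$. For the isoperimetric inequality in $\HH$, which we do not use, see \cite{CKL2}.

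We leave open the cases of one-sided surfaces, of sub-Finsler areas, and of index one with $H=0$.

\subsection*{Plan of the paper}
Section~\ref{sec:prel} fixes the notation, and Section~\ref{sec:lag} constructs the Lagrangian parametrizations. The singular set is studied in Section~\ref{sec:first} and the second variation in Section~\ref{sec:second}. Theorems~\ref{thm:index} and~\ref{thm:main} are proved in Sections~\ref{sec:pansu} and~\ref{sec:min}. Section~\ref{sec:ex} constructs the eikonal graphs.

\section{Preliminaries and notation}\label{sec:prel}

We use the coordinates of \cite{NS}, in which $X=\partial_x-\frac y2\partial_z$, $Y=\partial_y+\frac x2\partial_z$ and $Z=\partial_z$. Lengths refer to the metric that makes this frame orthonormal. Put $\x=(x,y)$, and for $v\in\R^2$ put $Jv=(-v_2,v_1)$ and $\hat v=v_1X+v_2Y$. Let
\[
\theta=dz-\tfrac12J\x\cdot d\x,\qquad \Omega=\theta\wedge d\x,\qquad \vol=\theta\wedge dx\wedge dy .
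\]
Then $d\theta=-dx\wedge dy$, and $\Omega$ is a closed $\R^2$-valued $2$-form.

To include immersed surfaces, we pull these objects back to a $3$-manifold $M$ by a local diffeomorphism $M\to\HH$. A \emph{Lipschitz surface} is a closed, connected, oriented subset $\Sigma\subset M$ that is locally a Euclidean Lipschitz graph over some plane. It is \emph{complete} if its length distance is complete, so that closed balls are compact. For $M=\HH$, completeness and orientability are automatic. We say that $\Sigma$ \emph{is} a given subset of $\HH$ if it is mapped homeomorphically onto it.

On $\Sigma$ write $\Omega=e\,dA$ with $dA\ge0$ and $|e|=1$. Then $dA$ is the sub-Riemannian area, and $\hat e$ spans the horizontal tangent line wherever $dA\neq0$. For a smooth compactly supported vector field $V$ on $M$, with flow $\Phi_\eps$, define
\[
\mathscr A_V(\eps)=\int_{\Sigma\cap\spt V}|\Phi_\eps^*\Omega|,\qquad
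\mathscr V_V(\eps)=\int_0^\eps\!\!\int_\Sigma\Phi_t^*(i_V\vol)\,dt,
\]
and $\mathscr F_V=\mathscr A_V-H\mathscr V_V$.

\begin{definition}
The surface $\Sigma$ has \emph{constant mean curvature} $H$ if the right derivative of $\mathscr F_V$ at $0$ is non-negative for every $V$. It is \emph{weakly stable} if, moreover, $\mathscr F_V''(0)\ge0$ whenever $\mathscr F_V$ is smooth near $0$ and $\mathscr V_V'(0)=0$. It is \emph{stable} if $H=0$ and this holds without the condition on $\mathscr V_V'(0)$.
\end{definition}

The flow of a \emph{contact field} $V_\psi=\psi Z+(Y\psi)X-(X\psi)Y$ multiplies $\theta$ by a function, hence $\Omega$ by a smooth matrix function. So $\mathscr F_{V_\psi}$ is smooth near $0$. The \emph{contact index} of $\Sigma$ is the index of the quadratic form $\psi\mapsto\mathscr F_{V_\psi}''(0)$ on $C_c^\infty(M)$. It is at most one if $\Sigma$ is weakly stable.

An \emph{$H$-curve} is a curve with velocity $\hat v$, where $|v|=1$ and $v'=-HJv$. It is a line if $H=0$ and a helix otherwise. For $H\ne0$, the $H$-curves of length $2\pi/|H|$ issuing from one point form a topological sphere, the \emph{Pansu sphere}.

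Let $E\subset\R$ be a Borel set, and let $\gamma:E\to M$ and $\vartheta:E\to\R$ be Lipschitz. Let $s\mapsto F(s,\tau)$ be the $H$-curve that leaves $\gamma(\tau)$ in the direction of angle $\vartheta(\tau)$. We call $F$ a \emph{Lipschitz family} and set $h=\theta(\partial_\tau F)$. Primes denote derivatives in $s$. Since $h'=d\theta(\partial_sF,\partial_\tau F)$, for almost every $\tau$ we have
\begin{equation}\label{eq:h}
h'=-Jv\cdot\partial_\tau\x,\qquad h''=-\partial_\tau\vartheta-Hv\cdot\partial_\tau\x,\qquad h'''=-H^2h' .
\end{equation}

In Sections~\ref{sec:lag}--\ref{sec:min}, $\Sigma$ is a complete Lipschitz surface with constant mean curvature $H$. Reversing its orientation changes the signs of $e$ and $H$.

\section{Existence and regularity of Lagrangian parametrizations}\label{sec:lag}

\subsection{Charts}
Let $k$ be an affine function of $\x$. The $\R^2$-valued form $k\,d\x+\theta\,J\nabla k$ is closed; let $P$ be a primitive. Where $k>0$, the map $P$ is a submersion whose fibres are the orbits of $V_k$, the function $k$ is constant on these, and
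\begin{equation}\label{eq:P}
\Omega=\frac\theta k\wedge dP,\qquad
dP_1\wedge dP_2=k^2dx\wedge dy+k\,dk\wedge\theta=-k^3\,d\Big(\frac\theta k\Big).
\end{equation}
The directions along which $\Sigma$ is a Lipschitz graph near $p\in\Sigma$ form an open set. We can therefore choose $k$ with $k(p)>0$ so that $V_k(p)$ is one of them. Then $P|_\Sigma$ is biLipschitz near $p$, and its restriction to the preimage of a small disc $B$ is called a \emph{chart}. A chart is \emph{positive} if it preserves orientation and \emph{negative} otherwise. We discuss positive charts; negative ones are handled by reversing the orientation.

Choose a smooth field $\mathbf a$ near $\overline B$ with $|\mathbf a|\le\frac12$ and $\operatorname{curl}\mathbf a=-H/k$, taking $\mathbf a=0$ if $H=0$. Let $\mathsf d$ be the asymmetric distance given by the Finsler length $\int(|\dot\xi|-\mathbf a\cdot\dot\xi)$. Its geodesics are the curves of curvature $-H/k$. We always take $B$ so small that the following standard facts hold \cite[Chapter~6]{BCS}. Geodesics in $\overline B$ are the unique minimizers between their points, and $\mathsf d$ is smooth off the diagonal. The geodesics from any $\xi\in B$ reach $\partial B$ transversally and give polar coordinates on $\overline B\setminus\{\xi\}$.

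In the chart write $\Omega=m\,d\xi_1\wedge d\xi_2$, with $m\in L^\infty(B;\R^2)$. By \eqref{eq:P}, $\operatorname{div}m=k^{-3}$.

\begin{lemma}\label{lem:rho}
There is a Lipschitz function $\rho$ on $\overline B$ such that $m=|m|(\nabla\rho+\mathbf a)$ and
\begin{equation}\label{eq:max}
\rho(\xi)=\max_{\eta\in\partial B}\big(\rho(\eta)-\mathsf d(\xi,\eta)\big)\qquad\text{for all }\xi\in\overline B .
\end{equation}
\end{lemma}
\begin{proof}
For $\varphi\in C_c^\infty(B)$ let $V=(\varphi\circ P)V_k$, cut off away from the chart. Its flow preserves $P$ and adds $\eps\,d\varphi$ to $\theta/k$, so it changes $m$ into $m+\eps J\nabla\varphi$. Also $i_V\vol=k^{-1}\varphi\,dP_1\wedge dP_2$. Hence
\[
\int_{\{m\ne0\}}\frac m{|m|}\cdot J\nabla\varphi+\int_{\{m=0\}}|J\nabla\varphi|\ge H\int_B\frac\varphi k=\int_B\mathbf a\cdot J\nabla\varphi .
\]
By the Hahn--Banach theorem in $L^1(B;\R^2)$, the field $m/|m|$ extends to a field $e$ on $B$ with $|e|\le1$ and $\operatorname{curl}(e-\mathbf a)=0$. Write $e=\nabla\rho+\mathbf a$. The right-hand side $\rho_*$ of \eqref{eq:max} satisfies $|\nabla\rho_*+\mathbf a|\le1$ and $\rho_*\le\rho$, with equality on $\partial B$. So
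\[
\int_Bk^{-3}(\rho-\rho_*)=\int_B\big(m\cdot(\nabla\rho_*+\mathbf a)-|m|\big)\le0,
\]
and $\rho=\rho_*$.
\end{proof}

\subsection{Rays and rulings}
We keep the notation $e=\nabla\rho+\mathbf a$. A \emph{ray} from $\xi\in B$ is the geodesic from $\xi$ to a maximizer in \eqref{eq:max}. Let $\E(\xi)\subset\mathbb S^1$ be the set of initial directions of these rays. Let $B^\circ$ be the set of points interior to some ray, and $S$ the set of points with at least two rays. If $\E(\xi)=\{e_+,e_-\}$, we put
\[
c=|e_+-e_-|,\qquad n=(e_+-e_-)/c,\qquad T=Jn .
\]
The next lemma uses only \eqref{eq:max}. Part (d) is a case of the $SBV$ regularity found by Ambrosio and De Lellis \cite{AD}.

\begin{lemma}\label{lem:rays}
\begin{enumerate}[label=(\alph*),leftmargin=*]
\item The function $\rho$ is locally semiconvex, $\E$ has closed graph, and $\partial\rho+\mathbf a=\conv\E$.
\item If $\xi$ lies on a ray, at distance at least $\eps$ from its initial point and from $\partial B$, then $|v-e(\xi)|\le C_\eps|\xi'-\xi|$ for all $\xi'\in B$ and $v\in\E(\xi')$.
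\item Only countably many points have more than two rays. There are countably many simple Lipschitz curves in $S$ such that each point with exactly two rays is interior to one of them.
\item The set $B\setminus B^\circ$ is negligible, and the singular part of $De$ is $c\,n\otimes n\,\mathcal H^1\llcorner S$.
\end{enumerate}
\end{lemma}
\begin{proof}
Part (a) holds for every maximum of a compact family of smooth functions \cite[Section~3.4]{CS}, since $-\nabla_\xi\mathsf d=v-\mathbf a$.

In (b), let $\xi_0$ be the initial point. The function $\rho(\xi_0)+\mathsf d(\xi_0,\cdot)$ touches $\rho$ from above at $\xi$. After adding a quadratic polynomial, $\rho$ is therefore convex near $\xi$ and lies between $0$ and $C|\cdot-\xi|^2$. Its subgradients at $\xi'$ are then $O(|\xi'-\xi|)$.

For (c), the subdifferential of a semiconvex function has interior at only countably many points. If $\xi$ has exactly two rays, enclose their endpoints in the interiors of two disjoint closed arcs of $\partial B$, taken from a fixed countable family. Let $\rho_\pm$ be the maxima in \eqref{eq:max} over these arcs. Near $\xi$ we have $\rho=\max(\rho_+,\rho_-)$, and $\nabla(\rho_+-\rho_-)$ is close to $e_+-e_-\ne0$. So $\{\rho_+=\rho_-\}$ is a Lipschitz curve near $\xi$, contained in $S$. Countably many such curves suffice by Lindel\"of's theorem.

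For (d), fix a closed disc $K\subset B$, and let $\Pi_t(\xi,v)$ be the point at Euclidean arclength $t$ on the geodesic with initial data $(\xi,v)$. Then $\Pi_t=\xi+tv+O(t^2)$ in $C^1$. On the graph of $\E$ over $K$, semiconvexity gives $(v-v')\cdot(\xi-\xi')\ge-C|\xi-\xi'|^2$. Hence, for small $t>0$,
\begin{equation}\label{eq:minty}
|\Pi_t(\xi,v)-\Pi_t(\xi',v')|\ge\tfrac12\big(|\xi-\xi'|+t|v-v'|\big).
\end{equation}
Let $\mathcal N$ be the part of this graph over $K\setminus B^\circ$. By (b), the Borel sets $\Pi_t(\mathcal N)$ are pairwise disjoint, so one of them is negligible. Thus $\mathcal H^2(\mathcal N)=0$, and $K\setminus B^\circ$ is negligible. Since $e$ is continuous off $S$, the coarea formula and Eilenberg's inequality give
\[
|De_i|\big(K\setminus(B^\circ\cup S)\big)\le\int\mathcal H^1(\mathcal N\cap\{v_i=t\})\,dt=0 .
\]
At $\xi\in B^\circ$ we have $|De|(B_r(\xi))=O(r^2)$, by (b), the bound $|D^2\rho|\le\operatorname{tr}D^2\rho+C$ and the divergence theorem. So the singular part of $De$ is concentrated on $S$. There, by (c), it is the jump part, with traces $e_\pm$. It is symmetric and non-negative by (a), which gives the formula.
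\end{proof}

\begin{lemma}\label{lem:lift}
Rays lift to $H$-curves in $\Sigma$ with the same directions, and $m\ne0$ almost everywhere.
\end{lemma}
\begin{proof}
Since $m=|m|e$, in the chart $\theta(e)=0$ almost everywhere. By \eqref{eq:minty} and Fubini's theorem, the ray from almost every point begins with a piece of locally uniform length whose lift is horizontal. As $dP=k\,d\x$ on horizontal vectors, this lift is an $H$-curve. By Lemma~\ref{lem:rays}(b) and continuity, the same holds at every point of $B^\circ$.

Each ray crosses transversally, at an interior point, one of the lines $\{\xi_i=\text{rational}\}$. So, by Lemma~\ref{lem:rays}(b), the lifts are covered by countably many Lipschitz families. By the area formula, almost every point is of the form $F(s,\tau)$ with $dF$ of rank two. If $m=0$ there, then the tangent plane is horizontal, and $h=0\ne h'$. For each $\tau$ this happens for only countably many $s$.
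\end{proof}

Thus $e$ is defined almost everywhere on $\Sigma$. The set $\E(p)$ is the set of its essential limit values at $p$, so it does not depend on the chart, and neither does $S$. A \emph{ruling} is a maximal $H$-curve in $\Sigma$, defined on an open interval, along which $\E$ consists of the direction of the curve only. In a positive chart the rulings are the rays, and in a negative chart they are the reversed rays. Their union $\Sigma^\circ$ has full measure. We record three properties.

\begin{enumerate}[label=(R\arabic*),leftmargin=*]
\item No ruling ends in a positive chart, and none begins in a negative chart. So a point that lies in charts of both signs is in $\Sigma^\circ$. Therefore $\Sigma\setminus\Sigma^\circ$ splits into the set $N^+$ of initial points and the set $N^-$ of final points of rulings, and $\overline{N^+}\cap\overline{N^-}=\emptyset$. We put $S^\pm=S\cap N^\pm$.
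\item The rulings that meet a given compact set have length bounded below.
\item A limit of pieces of rulings is a piece of a ruling, apart from its endpoints.
\end{enumerate}
By completeness, a ruling that is not infinite in some direction has an endpoint in $\Sigma$.

\subsection{Change of variables}
Write $g_s$ for the derivative of $g$ along the rulings, and let $\mu=e\cdot d\x$. At almost every point $e$ is differentiable, by Alexandrov's theorem, and $e_s=-HJe$. So we can define functions $b$ and $q$ by
\begin{equation}\label{eq:bq}
Je\cdot d\x=-b\,\theta,\qquad de=-Je\,(q\,\theta+H\mu).
\end{equation}
Then $\theta\wedge\omega=\omega(\hat e)\,dA$ for every $1$-form $\omega$, we have $dx\wedge dy=b\,dA$, and the Riemannian area is $\sqrt{1+b^2}\,dA$. Since $q\,dA=\mu\wedge(Je\cdot de)$, the measure $|q|\,dA$ is locally finite.

A \emph{family of rulings} is a Lipschitz family in which $F(\cdot,\tau)$ parametrizes a ruling on an interval $I_\tau$ with $0\in\overline{I_\tau}$, and distinct $\tau$ give distinct rulings. The rulings with $h\equiv0$ cover a negligible set, and we discard them.

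\begin{theorem}\label{thm:lag}
The rulings can be partitioned into countably many families, one of which may be prescribed. For almost every $\tau$, after a change of sign of $h(\cdot,\tau)$ if necessary, $I_\tau$ is a connected component of $\{h(\cdot,\tau)>0\}$. Moreover,
\[
dA=h\,ds\,d\tau,\qquad h'=bh,\qquad h''=qh .
\]
\end{theorem}
\begin{proof}
Take the families in the proof of Lemma~\ref{lem:lift} for countably many charts. Subdivide them so that no ruling occurs twice in one family, and delete from each family the rulings of the preceding ones. The area formula gives $dA=|h|\,ds\,d\tau$. Evaluating \eqref{eq:bq} on $\partial_\tau F$ and using \eqref{eq:h} gives the other two identities.

By \eqref{eq:P}, $b>k_s/k$ in positive charts and $b<k_s/k$ in negative ones. Near a zero of the analytic function $h(\cdot,\tau)$, the quotient $h'/h$ is unbounded both above and below. So $h$ has no zero in $I_\tau$ for almost every $\tau$, and we take it positive. For $g\in\Lip_c(\Sigma)$, Stokes' theorem for $g\theta$ reads
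\begin{equation}\label{eq:parts}
0=\int_\Sigma(g_s+bg)\,dA=\iint(gh)'\,ds\,d\tau .
\end{equation}
Take $g\ge0$ supported in one chart. By (R1), all boundary terms have the same sign. Hence $h$ vanishes at the endpoints of almost every ruling.
\end{proof}

It follows that \eqref{eq:parts} holds for every compactly supported $g$ that is smooth along the rulings, with $g$ and $g_s$ bounded.

Integrals in $d\tau$ will run over all families. The initial point of a ruling is $p_\tau$, and $[g]$ is the final value of $g$ minus its initial value, where an infinite end contributes zero. If $H\neq0$, an unbounded ruling has $I_\tau=\R$. If $H=0$, it is a line or a half-line, and $h''\ge0$. On a bounded ruling of length $L$, with $s$ measured from the midpoint,
\begin{equation}\label{eq:profile}
h=h_0\,\frac{\cos Hs-\cos\beta}{1-\cos\beta},\qquad\beta=\frac{|H|L}2\le\pi .
\end{equation}
For $H=0$ this means $h=h_0(1-4s^2/L^2)$. We set
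\begin{equation}\label{eq:kappa}
\kappa=\frac1{L^2}\int(H^2h-h'')\,ds=\frac1{L^2}\Big(2|h'(\pm\tfrac L2)|+H^2\!\int h\,ds\Big),
\end{equation}
and $\kappa=0$ on unbounded rulings. The measure $\kappa\,d\tau$ does not depend on the choice of families. As $\beta$ ranges over a compact interval, $\kappa$ is comparable to $h_0L^{-3}$, and
\begin{equation}\label{eq:size}
h\le C\kappa L^3,\qquad|h'|\le C\kappa L^2,\qquad|h''|+|Hh'|+H^2h\le C\kappa L .
\end{equation}

\section{Consequences of the first variation}\label{sec:first}

Let $d\ell$ be the length measure on $S$. An \emph{arc} is a compact simple curve in $\Sigma$, parametrized by length, that lies in $S$ at almost every time. By (R1), it is contained in $\overline{N^+}$ or in $\overline{N^-}$. Given $o\in S^+$, let $r(p)\in[0,\infty]$ be the infimum of the lengths of the arcs from $o$ to $p$, with $r(o)=0$. We call $\{r<\infty\}$ the \emph{class} of $o$. Two classes are equal or disjoint. This section leads to the following inequality.

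\begin{theorem}\label{thm:GB}
Let $R>0$ and $\Psi(t)=(1-t/R)_+^2$. Then
\[
\int_S\Psi'(r)^2c\,d\ell\le\frac{16\pi}{3R}+\frac89\,\mathcal P_R,\qquad\text{where }\ \mathcal P_R=\int_{\{p_\tau\in S\}}\Psi(r(p_\tau))^2\kappa\,d\tau .
\]
\end{theorem}

What matters is that $\frac89<1$. The proof follows three lemmas.

\begin{lemma}\label{lem:balance}
At $\ell$-almost every point, $S$ has the horizontal tangent $\hat T$; we write $g_T$ for the derivative along it. If $\omega$ is a finite sum of forms $g\,df$ with $f,g\in\Lip_c(\Sigma)$, then
\begin{equation}\label{eq:star}
\int_\Sigma e\,d\omega=\int_\Sigma Je\,(q\theta+H\mu)\wedge\omega+\int_SJT\,\omega(\hat T)\,c\,d\ell .
\end{equation}
The vector $\mathbf f=h''e+Hh'Je$ is constant on each ruling, and for $g\in\Lip_c(\Sigma)$
\begin{align}
\int_Sg\,c\,d\ell&=-\int[gh']\,d\tau,\label{eq:mass}\\
\int_STg_T\,c\,d\ell&=-\int_\Sigma(qe+HbJe)\,g_s\,dA=-\int\mathbf f\,[g]\,d\tau .\label{eq:force}
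\end{align}
\end{lemma}
\begin{proof}
Formula \eqref{eq:star} is local and independent of the orientation, so we work in a positive chart. Integrate by parts, using \eqref{eq:bq} and Lemma~\ref{lem:rays}(d). This gives \eqref{eq:star} with the last term in the form $\int_SJT\,\omega(T)\,c\,d\mathcal H^1$, computed in $B$. A Lipschitz $f$ is handled by mollification, since its tangential derivatives then converge weakly$^*$ on each curve of $S$.

As $m\ne0$ almost everywhere, the first variation is linear in $V$, so
\begin{equation}\label{eq:first}
\int_\Sigma e\cdot d(i_V\Omega)=H\int_\Sigma i_V\vol .
\end{equation}
For $V=\hat w$ we have $i_V\Omega=-w\theta$. The integral over $\Sigma$ on the right of \eqref{eq:star} then contributes $H\int w\cdot Je\,dA=H\int i_V\vol$. So the integral over $S$ vanishes for all $w$, that is, $\theta$ vanishes along $S$. Since $dP=k\,d\x$ on horizontal vectors, the tangent is $\hat T$ and \eqref{eq:star} follows.

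Apply \eqref{eq:star} to the components of $g\,Jd\x$ and take the trace. This gives $-\int bg_s\,dA=\int qg\,dA+\int_Sg\,c\,d\ell$, which is \eqref{eq:mass}. For \eqref{eq:force} take $\omega=dg$, and use $Je\,\mu=Jd\x-be\,\theta$ and $\int d\x\wedge dg=0$. Finally, $\mathbf f'=0$ by \eqref{eq:h}.
\end{proof}

By \eqref{eq:mass}, $c\,d\ell$ is the image of $|h'|\,d\tau$ under the endpoint maps. Together with \eqref{eq:profile}, \eqref{eq:kappa} and (R2), this has two consequences.
\begin{enumerate}[label=(R\arabic*),leftmargin=*,start=4]
\item Almost every bounded ruling with $\beta<\pi$ starts on one of the curves of Lemma~\ref{lem:rays}(c).
\item The rulings with an endpoint in a given compact set have finite $\kappa\,d\tau$-measure.
\end{enumerate}

\begin{lemma}\label{lem:tube}
Let $d$ be the Euclidean distance from a piece of ruling of length $2\eps$ with midpoint $p_0$. Near $p_0$ we have $|(d^2)_s|+|(d^2)_{ss}|\le Cd^2$ on $\Sigma^\circ$, and $|(d^2)_T|\le Cd^2$ almost everywhere on $S$. For fixed $\eps$, the estimates are locally uniform in $p_0$.
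\end{lemma}
\begin{proof}
By Lemma~\ref{lem:rays}(b), every $v\in\E(p)$ is $Cd(p)$-close to the direction of the ruling at the point nearest to $p$. So is one of the vectors $\pm T$, which bisect $e_\pm$. The $H$-curve from $p$ in such a direction is thus $Cd(p)$-close to the ruling in $C^2$. In tubular coordinates, $d^2=|\nu|^2$ for the normal coordinate $\nu$, and along that curve $|\nu'|+|\nu''|\le Cd$ at $p$.
\end{proof}

Let $\gamma$ be an arc in $\overline{N^+}$. For almost every $t$, the point $\gamma(t)$ has exactly two rays and $\dot\gamma=\pm\hat T$. Choose their angles $\vartheta_-<\vartheta_+<\vartheta_-+2\pi$ so that $\dot\gamma$ has angle $\frac12(\vartheta_++\vartheta_-)$, and put $\alpha=\frac12(\vartheta_+-\vartheta_-)$. Then $c=2\sin\alpha$, and reversing $\gamma$ changes $\alpha$ into $\pi-\alpha$.

\begin{lemma}\label{lem:arcs}
\begin{enumerate}[label=(\alph*),leftmargin=*]
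\item A finite union of arcs is a finite graph.
\item There are arcs $\Gamma_1,\Gamma_2,\ldots\subset S$ that cover $S$ up to a countable set, such that every arc with endpoints in $S$ is covered by finitely many of them.
\item Along an arc in $\overline{N^+}$, for suitable representatives of the angles and some $C$, the functions $\pm\vartheta_\pm-Ct$ are non-increasing.
\item If arcs $\gamma_i\subset\overline{N^+}$ issue from one point and are otherwise disjoint, then $\sum_i\alpha_i(0^+)\le\pi$.
\end{enumerate}
\end{lemma}
\begin{proof}
An arc that met a ruling would run along it for some time, by Lemma~\ref{lem:tube} and Gr\"onwall's lemma. So arcs avoid $\Sigma^\circ$. Now work in a positive chart. Every Jordan curve in $B$ meets $B^\circ$, because a ray from a point inside it must reach $\partial B$. Hence two arcs in $B$ have connected intersection. Cutting arcs into short pieces, we obtain (a).

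The rays from $\xi$ divide $B$ into open \emph{sectors}, one for each component of $\mathbb S^1\setminus\E(\xi)$. An arc that issues from $\xi$ stays in one sector. We claim that two arcs that meet only at their initial point $\xi$ lie in different sectors. Otherwise, join them within the sector by a simple path $\sigma$ that meets them only at its ends. This gives a Jordan domain with $\xi$ on its boundary. Rays from its points must leave it through $\sigma$. Letting these points tend to $\xi$, we find a ray from $\xi$ that meets $\sigma$, which is absurd.

Consequently, interior points of arcs belong to $S$, and two arcs that enter the same sector share an initial piece. For (b), take the curves of Lemma~\ref{lem:rays}(c) in countably many charts. At each point with more than two rays, add one short arc in each sector that is entered by an arc. An arc contained in $S$ is then locally covered by two of the chosen arcs.

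For (c), let $\mathcal S(t)$ be the sector at $\gamma(t)$ that contains the rest of $\gamma$, and let $t<t'$. The rays from $\gamma(t)$ and from $\gamma(t')$ are disjoint in $B$. So the former lie in the sector at $\gamma(t')$ that contains $\gamma(t)$, which differs from $\mathcal S(t')$ by the claim. Therefore $\mathcal S(t')\subset\mathcal S(t)$, and the two rays that bound $\mathcal S(t)$ end at points of $\partial B$ that move monotonically towards each other. The initial angle of the geodesic from $\xi$ to $\eta\in\partial B$ is increasing in $\eta$ and locally Lipschitz in $\xi$. So the angles of these two rays satisfy (c). They equal $\vartheta_\pm$ almost everywhere, since $\dot\gamma(t)$ points into the closure of $\mathcal S(t)$.

The same monotonicity shows that $2\alpha_i(0^+)$ is at most the opening of the sector entered by $\gamma_i$. These sectors are distinct, which proves (d).
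\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:GB}]
Let $G_j$ be the component of $o$ in $\{o\}\cup\Gamma_1\cup\dots\cup\Gamma_j$. Let $r_j$ be the distance from $o$ within $G_j$, with $r_j=\infty$ elsewhere. By Lemma~\ref{lem:arcs}(b), $r_j\downarrow r$ on $S$. Subdivide and orient the finite graph $G_j$ so that $r_j$ increases at unit speed along each edge, and put $\sigma=(2\dot\alpha)_+$.

By Lemma~\ref{lem:arcs}(c), $2\alpha$ increases along an edge by at most $\int\sigma\,d\ell$. By (d), the values of $2\alpha$ on the edges leaving $o$ add up to at most $2\pi$. Every other vertex has an incoming edge. By (d), applied to this edge reversed and to the outgoing edges, the outgoing values of $2\alpha$ add up to at most the incoming one. Since $c\le2\alpha$, summation gives the Gauss--Bonnet inequality
\[
\sum_{\{r_j=t\}}c\le2\pi+\int_{\{r_j<t\}}\sigma\,d\ell\qquad\text{for almost every }t>0.
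\]
Multiply by $\Psi'(t)^2$ and integrate, noting that $\int_t^\infty\Psi'^2=\frac23\Psi|\Psi'|(t)$. With $\mathcal D_j=\int_{G_j}\Psi'(r_j)^2c\,d\ell$, we get
\begin{equation}\label{eq:Dj}
\mathcal D_j\le\frac{8\pi}{3R}+\frac23\int_{G_j}\sigma\,\Psi|\Psi'|(r_j)\,d\ell
\le\frac{8\pi}{3R}+\frac{\mathcal D_j}2+\frac29\int_{G_j}\frac{\sigma^2}c\Psi(r_j)^2d\ell .
\end{equation}

Almost all of an edge is covered by countably many sets on which $\vartheta_\pm$ are Lipschitz. On these sets the rulings with angles $\vartheta_\pm$ form families with $d\tau=d\ell$. By \eqref{eq:h}, at their initial points
\[
h=0,\qquad h'=\sin\alpha=\frac c2,\qquad -h''=\sigma_\pm:=\pm(\dot\vartheta_\pm+H\cos\alpha).
\]
If $\sigma_\pm>0$, the ruling is bounded by Theorem~\ref{thm:lag}. Then \eqref{eq:profile} and $\beta\cot\beta\le1$ give $\sigma_\pm\le c/L$, so its weight satisfies $\kappa_\pm\ge c/L^2\ge\sigma_\pm^2/c$. As $\sigma_++\sigma_-=2\dot\alpha$, we obtain $\sigma^2/c\le2(\kappa_++\kappa_-)$. So the last term of \eqref{eq:Dj} is at most $\frac49\mathcal P_R$. We conclude by monotone convergence.
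\end{proof}

\section{Consequences of the second variation}\label{sec:second}

Let $\delta$ be one plus the distance in $\Sigma$ from a fixed point. Thus $|\x|\le C\delta$ and $|z|\le C\delta^2$. Our goal is the following theorem, which we prove at the end of the section.

\begin{theorem}\label{thm:finite}
Suppose that $\Sigma$ has contact index at most one.
\begin{enumerate}[label=(\alph*),leftmargin=*]
\item If $H\ne0$, almost every ruling is bounded, and almost all those with $\beta=\pi$ have the same initial point.
\item $\int\kappa\,d\tau<\infty$.
\item If almost no ruling is a half-line and $\int\kappa L^4d\tau<\infty$, then $\int\kappa\,\delta(p_\tau)^4d\tau<\infty$. Moreover, if $\Sigma_b$ is the union of the bounded rulings,
\begin{equation}\label{eq:mink}
\int_{\Sigma_b}(3+4Hz_s)\,dA=0 .
\end{equation}
\end{enumerate}
\end{theorem}

\begin{lemma}\label{lem:second}
Let $V=\psi Z+\hat w$, and write $w=te+\varphi Je$ on $\Sigma$. Assume that $V$ is a contact field, or that $b$ is bounded on $\spt V$. Then $\mathscr F_V$ is smooth near $0$, $\mathscr V_V'(0)=\int(\varphi+b\psi)\,dA$, and, with $\Theta=\varphi_s+b(\varphi+\psi_s)$,
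\begin{equation}\label{eq:second}
\begin{split}
\mathscr F_V''(0)={}&\int_\Sigma\big(\Theta^2-q(\varphi^2+2\varphi\psi_s)-H^2\varphi^2\big)dA\\
&-\int_S(w\cdot JT)(w\cdot JT+2\psi_T)\,c\,d\ell .
\end{split}
\end{equation}
\end{lemma}
\begin{proof}
In both cases $\Phi_\eps^*\Omega=e_\eps\,dA$, where $e_0=e$ and the $\eps$-derivatives of $e_\eps$ are bounded. So we can differentiate under the integral sign. Let $\nu=Jw\cdot d\x$, which equals $-tb\,\theta-\varphi\mu$ on $\Sigma$, and let $V'=(V\psi)Z+\widehat{Vw}$. Cartan's formula gives
\begin{align*}
\mathcal L_V\Omega&=d\psi\wedge d\x+\theta\wedge dw+w\,dx\wedge dy,\\
i_V\mathcal L_V\Omega&=i_{V'}\Omega+d(\psi w)+w(\nu-2d\psi),\\
i_V\vol&=\psi\,dx\wedge dy-\theta\wedge\nu,\\
\mathcal L_Vi_V\vol&=i_{V'}\vol+d(\psi\nu)-2d\psi\wedge\nu-\theta\wedge(Jw\cdot dw).
\end{align*}
Since $w_s=(t_s+H\varphi)e+(\varphi_s-Ht)Je$, we have $Je\cdot\mathcal L_V\Omega=(\Theta-Ht)\,dA$, and so
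\[
\mathscr F_V''(0)=\int(\Theta-Ht)^2dA+\int e\cdot d(i_V\mathcal L_V\Omega)-H\int\mathcal L_Vi_V\vol .
\]
The terms with $V'$ cancel by \eqref{eq:first}. Apply \eqref{eq:star} to $w(\nu-2d\psi)$. This produces the integral over $S$ in \eqref{eq:second}, and the terms with $d\psi\wedge\mu$ cancel. The remaining integrand on $\Sigma$ is
\[
(\Theta-Ht)^2-q(\varphi^2+2\varphi\psi_s)+Htb(\varphi+2\psi_s)+H(t\varphi_s-\varphi t_s)-H^2(t^2+\varphi^2).
\]
It differs from the one in \eqref{eq:second} by $-H((t\varphi)_s+bt\varphi)$, whose integral is zero by \eqref{eq:parts}.
\end{proof}

Consider pairs $\phi=(g,u)$ of measurable functions on $S$ and on $\Sigma$, with $u$ locally absolutely continuous along the rulings, for which the seminorm given by
\[
\|\phi\|^2=\int_Sg^2c\,d\ell+\int\|u\|_\tau^2\,d\tau,\qquad\|u\|_\tau^2=\int_{I_\tau}\big(hu_s^2+(|h''|+H^2h)u^2\big)ds,
\]
is finite. We write $\|\phi\|_K$ when the integrals are restricted to $K\subset\Sigma$. Put
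\[
Q(\phi)=\int_Sg^2c\,d\ell+\int_\Sigma\big(u_s^2+(q-H^2)u^2\big)dA,\qquad\mathcal M(\phi)=\int_\Sigma u\,dA,
\]
the latter when it converges. For smooth $\psi$ let $\psi^\sharp=(\psi_T,\psi_s)$. A contact field has $\varphi=-\psi_s$ and $w\cdot JT=-\psi_T$, so
\[
\mathscr F_{V_\psi}''(0)=Q(\psi^\sharp),\qquad\mathscr V_{V_\psi}'(0)=-2\mathcal M(\psi^\sharp).
\]
Let $\XX$ be the closure of $\{\psi^\sharp:\psi\in C_c^\infty(M)\}$. The form $Q$ is continuous, so its index on $\XX$ is the contact index.

Although $S$ may be dense, the rulings can be varied independently of each other.

\begin{lemma}\label{lem:local}
Let $f\in C_c^\infty((s_1,s_2))$, and let $E$ be a compact set of parameters of one family, with $[s_1,s_2]\subset I_\tau$ on $E$. Then there are $\psi_j\in C_c^\infty(M)$, supported arbitrarily near $K=F([s_1,s_2]\times E)$, such that $(\psi_j)_T\to0$ in $L^2(c\,d\ell)$ and
\[
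\big(\psi_j,(\psi_j)_s,(\psi_j)_{ss}\big)\to\mathbf 1_K\,(f,f',f'')\qquad\text{in }L^2\big((1+|q|)\,dA\big).
\]
\end{lemma}
\begin{proof}
Given $\tau_0\in E$, extend $f$ from the ruling $\tau_0$ to a function $\tilde f\in C_c^\infty(M)$, supported in a thin tube around a compact part of $F((s_1,s_2),\tau_0)$. For $\tau$ near $\tau_0$, the function $\tilde f\circ F(\cdot,\tau)$ is as close to $f$ in $C^2$ as we wish. Up to a set of small measure, $E$ splits into finitely many disjoint compact sets lying in such neighbourhoods. So it suffices to approximate $\mathbf 1_K(\tilde f,\tilde f_s,\tilde f_{ss})$ when $E$ is close to $\tau_0$.

Let $d_\tau$ be the distance from $F([s_1,s_2],\tau)$. Take a $1/j$-net $\{\tau_i\}$ of $E$ with at most $Cj$ points, and set $\Xi_j=j^{-3/2}\sum_id_{\tau_i}^{-2}$. Then $\Xi_j\to\infty$ on $K$, and $\Xi_j\to0$ locally uniformly off $K$. On $\spt\tilde f$, Lemma~\ref{lem:tube} bounds $(\Xi_j)_s$, $(\Xi_j)_{ss}$ and $(\Xi_j)_T$ by $C\Xi_j$. Let $\zeta$ be smooth, equal to $0$ on $[0,1]$ and to $1$ on $[2,\infty]$, and put $\psi_j=\zeta(\Xi_j)\tilde f$. These functions are smooth, and the three derivatives above are bounded uniformly in $j$. For large $j$, $\psi_j$ equals $\tilde f$ near any given point of $K$ and vanishes near any given point outside $K$. Since $K\cap S=\emptyset$, dominated convergence concludes the proof.
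\end{proof}

We call the pairs $(0,\mathbf 1_Kf')$ \emph{elementary}; they belong to $\XX$. For locally Lipschitz $\psi$, let $\psi^\flat=(\psi_T,u)$, where $u=[\psi]/L$ on bounded rulings and $u=0$ on the others. By \eqref{eq:kappa} and \eqref{eq:size},
\begin{equation}\label{eq:flat}
Q(\psi^\flat)=\int_S\psi_T^2\,c\,d\ell-\int\kappa[\psi]^2d\tau,\qquad
\|\psi^\flat\|^2\le\int_S\psi_T^2\,c\,d\ell+C\int\kappa[\psi]^2d\tau .
\end{equation}

\begin{lemma}\label{lem:X}
\begin{enumerate}[label=(\alph*),leftmargin=*]
\item Let $\|(0,u)\|<\infty$. Suppose that, on almost every ruling, $u$ is smooth up to the endpoints, has bounded support and, unless the ruling is a half-line, satisfies $\int u\,ds=0$. Then $(0,u)\in\XX$.
\item If $\psi\in\Lip_c(\Sigma)$, then $\psi^\flat\in\XX$.
\end{enumerate}
\end{lemma}
\begin{proof}
(a) On each ruling, $u$ is a $\|\cdot\|_\tau$-limit of derivatives of functions in $C_c^\infty(I_\tau)$. Indeed, on a half-line we can first remove the integral of $u$ with a bump $R^{-1}\zeta(s/R)$, whose squared norm is $O(1/R)$. Then $u=f'$, where $f$ has bounded support and vanishes at the endpoints. Near an endpoint $s=0$ we have $h\le C|s|$. If $\zeta_\eps$ is a logarithmic cut-off, equal to $1$ for $|s|<\eps^2$ and to $0$ for $|s|>\eps$, then $\|(\zeta_\eps f)'\|_\tau^2=O(1/|\log\eps|)$.

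Choose the approximating functions measurably in $\tau$ from a fixed countable dense set, with errors of small square integral. The result is a countable orthogonal sum of limits of elementary pairs, so it lies in $\XX$.

(b) We have $\|\psi^\flat\|<\infty$ by (R5). If $\psi$ is smooth, (a) applies to $\psi^\sharp-\psi^\flat$. In general, extend $\psi$ to $M$ and mollify. The first components converge weakly in $L^2(c\,d\ell)$, and the second ones converge strongly by (R5). The closed subspace $\XX$ is weakly closed.
\end{proof}

The function $r$ of Section~\ref{sec:first} need not be continuous on $\Sigma$. We approximate it by weighted distances, a device familiar from analysis on metric spaces.

\begin{lemma}\label{lem:test}
For $o\in S^+$ and $R\ge1$ there is $\phi_R\in\XX$, carried by the class of $o$ and by the rulings that start there, such that
\[
Q(\phi_R)\le\frac{17}R-\frac19\,\mathcal P_R .
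\]
Moreover, $\sup_R\|\phi_R\|_K<\infty$ for every compact $K$.
\end{lemma}
\begin{proof}
Fix $j$ and $\eps\in(0,1)$, and let $K_R$ be the closed ball of radius $R$ about $o$. Choose $j\le j_1<j_2<\cdots$ so large that the complements $O_i$ of $\Gamma_1\cup\dots\cup\Gamma_{j_i}$ satisfy $\sum_i\|\mathbf 1_{O_i\cap K_R}\|_{L^2(c\,d\ell)}<\eps$. The weights $w_N=1+\sum_{i\le N}\mathbf 1_{O_i}$ are lower semicontinuous. Let $d_N(p)$ be the infimum of $\int_\gamma w_N$ over the curves in $\Sigma$ from $o$ to $p$. Then $d_N$ is Lipschitz, $|(d_N)_T|\le w_N$, and $d_N\le r_j$.

The increasing limit $d_\infty$ satisfies $d_\infty\ge r$. Indeed, if $d_\infty(p)<\infty$, then almost optimal curves subconverge to a curve $\gamma$ from $o$ to $p$ with $\int_\gamma w_\infty\le d_\infty(p)$. This curve lies in $S$ almost everywhere, so it contains an arc from $o$ to $p$. In particular, $d_\infty=\infty$ on $N^-$.

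The pairs $\Psi(d_N)^\flat\in\XX$ have a weak limit point $\phi_R=(g,u)$. It satisfies $|g|\le|\Psi'(r)|w_\infty$, and $u=-\Psi(d_\infty(p_\tau))/L$ on bounded rulings. Hence
\[
Q(\phi_R)\le\big(\|\Psi'(r)\|_{L^2(c\,d\ell)}+2\eps\big)^2-\int\Psi(r_j(p_\tau))^2\kappa\,d\tau .
\]
As $j\to\infty$ the last integral tends to $\mathcal P_R$, which is finite by (R5). Since $16\pi/3<17$, Theorem~\ref{thm:GB} gives the estimate for large $j$ and small $\eps$. The local bound follows from $|g|\le2w_\infty\mathbf 1_{K_R}$, $|u|\le1/L$ and (R2).
\end{proof}

We fix a locally Lipschitz function $\chi:\Sigma\to[0,1]$ equal to $1$ near $\overline{N^+}$ and to $0$ near $\overline{N^-}$, and we put $\eta_R=\min(1,(2-\delta/R)_+)$. With $t=\x\cdot e$, along the rulings we have
\begin{equation}\label{eq:z}
z_s=\tfrac12J\x\cdot e,\qquad z_{ss}=-\tfrac12Ht,\qquad t_s=1+2Hz_s .
\end{equation}
On a bounded ruling, $Q$ is given by the operator $\mathscr Lu=-(hu')'+(h''-H^2h)u$, without boundary terms. If $H\neq0$ and $h=a(\cos Hs-\cos\beta)$, then
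\begin{equation}\label{eq:L}
\mathscr L\cos Hs=-aH^2,\qquad\mathscr L(1-\cos\beta\cos Hs)=-2H^2h .
\end{equation}

\begin{proof}[Proof of Theorem~\ref{thm:finite}]
By assumption, $\XX$ does not contain two $Q$-orthogonal elements on which $Q$ is negative. Thus, if $Q(\phi_0)<0$,
\begin{equation}\label{eq:one}
Q(\phi)\ge-\frac{Q(\phi,\phi_0)^2}{|Q(\phi_0)|}\qquad\text{for all }\phi\in\XX .
\end{equation}
Unless $Q\ge0$, we can take $\phi_0=\psi_0^\sharp$ with $\psi_0\in C_c^\infty(M)$. In either case there is a compact set $K$ with
\begin{equation}\label{eq:K}
Q(\phi)\ge-C\|\phi\|_K^2\qquad\text{for all }\phi\in\XX .
\end{equation}

(a) On an unbounded ruling $h$ is periodic, with mean $\bar h>0$. For $u=\zeta'(s/R)$ with $\zeta\in C_c^\infty(\R)$, the contribution of the ruling to $Q$ is $-RH^2\bar h\int\zeta'^2+o(R)$. If such rulings had positive measure, there would be two disjoint elementary pairs with $Q<0$.

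Let $\mathcal T=\{\beta=\pi\}$, and suppose that $p_\tau$ is not almost everywhere constant on $\mathcal T$. Then there are $\psi_1,\psi_2\in\Lip_c(\Sigma)$ with disjoint supports, vanishing on $N^-$, with $\int_{\mathcal T}a[\psi_i]^2d\tau>0$. For $\Lambda>0$, the pairs $\phi_i=\psi_i^\flat+\Lambda\,(0,\mathbf 1_{\mathcal T}[\psi_i]\cos Hs)$ lie in $\XX$ by Lemma~\ref{lem:X} and are $Q$-orthogonal. By \eqref{eq:L},
\[
Q(\phi_i)=Q(\psi_i^\flat)-2\Lambda H^2\int_{\mathcal T}a[\psi_i]^2d\tau .
\]
Both values are negative for large $\Lambda$, a contradiction.

(b) If the bounded rulings that start in $S$ within some class have positive measure, then $Q(\phi_R)<0$ for large $R$, by Lemma~\ref{lem:test}. Distinct classes give orthogonal pairs, so there is at most one such class. By \eqref{eq:K}, its $\mathcal P_R$ stays bounded as $R\to\infty$. By (R4), this proves $\int_{\{\beta<\pi\}}\kappa\,d\tau<\infty$. The set $\mathcal T$ has finite $\kappa\,d\tau$-measure by (a) and (R5).

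(c) Let $\delta_j=\min(\delta,j)$, and apply \eqref{eq:K} to $\psi^\flat$ with $\psi=\chi\eta_R\delta_j^2$. A ruling that meets $K$ has $\delta(p_\tau)\le C+L$, so $\|\psi^\flat\|_K^2\le C+C\int\kappa(1+L)^4d\tau$, independently of $j$ and $R$. As there are no half-lines, $c\,d\ell$ is the image of a measure bounded by the finite measure $C\kappa L^2d\tau$. Letting $R\to\infty$ in \eqref{eq:flat}, we get
\[
\int\kappa\,\delta_j(p_\tau)^4d\tau\le C+C\int\kappa L^2\delta_j(p_\tau)^2d\tau\le C'+\frac12\int\kappa\,\delta_j(p_\tau)^4d\tau .
\]
The first claim follows. Hence $\kappa L^2(\delta(p_\tau)+L)^2$ is integrable, and $\int_S\delta^2c\,d\ell<\infty$.

Now consider $W=\frac12|\x|^2\x+2zJ\x$. For every unit vector $v$,
\[
v\cdot dW(\hat v)=\tfrac32|\x|^2,\qquad Jv\cdot dW(\hat v)=2z .
\]
The horizontal derivatives of $\eta_RW$ along $\Sigma$ are bounded by $C\delta^2$, and $|\mathbf f|\le C\kappa L$. So we may apply \eqref{eq:force} to the components of $\eta_RW$, take the trace and let $R\to\infty$. Together with \eqref{eq:mass}, this gives
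\[
\int\mathbf f\cdot[W]\,d\tau=-\frac32\int_S|\x|^2c\,d\ell=\frac32\int\big[|\x|^2h'\big]\,d\tau .
\]
On a bounded ruling, by \eqref{eq:z},
\[
\mathbf f\cdot[W]-\frac32\big[|\x|^2h'\big]=\int(2Hz-3t)h'\,ds=\int(3+4Hz_s)h\,ds .
\]
This proves \eqref{eq:mink}.
\end{proof}

\section{Surfaces with non-zero mean curvature}\label{sec:pansu}

\begin{proof}[Proof of Theorem~\ref{thm:index}]
After a dilation and a choice of orientation, $H=1$. By Theorem~\ref{thm:finite}(a), $L\le2\pi$ almost everywhere, so all parts of that theorem apply. By \eqref{eq:size}, the total area $\mathscr A$ is finite. Hence $\mathcal M$ is continuous on $\XX$.

By \eqref{eq:flat} and the integrability of $\kappa\,\delta(p_\tau)^4$, as $R\to\infty$ the pairs $-(\chi\eta_R)^\flat$ converge to $(0,1/L)$, and the pairs $(z\eta_R)^\flat$ converge to $z^\flat$. Since $\|z^\sharp\|<\infty$ by \eqref{eq:z}, Lemma~\ref{lem:X} shows that $(0,1/L)$ and $z^\sharp$ belong to $\XX$.

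Let $\psi\in C_c^\infty(M)$. On $S$ we have $z_T\psi_T=\frac12T\cdot(\psi J\x)_T$, so \eqref{eq:force} gives
\[
\int_Sz_T\psi_T\,c\,d\ell=-\int_\Sigma\Big(qz_s\psi_s+\frac b2(t\psi_s+\psi)\Big)dA .
\]
Using \eqref{eq:z}, and then \eqref{eq:parts} with $g=t\psi_s+\psi$, we find
\[
Q(z^\sharp,\psi^\sharp)=-\int_\Sigma\Big(\frac t2\psi_{ss}+z_s\psi_s+\frac b2(t\psi_s+\psi)\Big)dA=\int_\Sigma\psi_s\,dA .
\]
So $Q(z^\sharp,\cdot)=\mathcal M$ on $\XX$. In particular $Q(z^\sharp)=-\frac34\mathscr A$ by \eqref{eq:mink}, and \eqref{eq:one} becomes
\begin{equation}\label{eq:BdC}
Q(\phi)+\frac4{3\mathscr A}\,\mathcal M(\phi)^2\ge0\qquad\text{for all }\phi\in\XX .
\end{equation}

On each ruling write $h=a(\cos s-\cos\beta)$ and let $u_0=1-\cos\beta\cos s$. Then
\[
\frac1\omega:=\int_{-\beta}^\beta u_0\,ds=2\beta-\sin2\beta,\qquad
0<I:=\int_{-\beta}^\beta hu_0\,ds=\frac32\int_{-\beta}^\beta h\,ds-a\sin^3\beta .
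\]
The function $u=\omega u_0$ has integral one on each ruling, with $|u|\le C/L$ and $|u_s|\le C/L^2$. Thus $\|u\|_\tau^2\le C\kappa$, and $(0,u)\in\XX$ by Lemma~\ref{lem:X}(a), applied to $u-1/L$. By \eqref{eq:L}, $Q((0,u))=-2\int\omega^2I\,d\tau$. So \eqref{eq:BdC} and the Cauchy--Schwarz inequality give
\[
0\le\Big(-2+\frac4{3\mathscr A}\int I\,d\tau\Big)\int\omega^2I\,d\tau=-\frac4{3\mathscr A}\int a\sin^3\beta\,d\tau\int\omega^2I\,d\tau .
\]
Hence $\beta=\pi$ almost everywhere.

By Theorem~\ref{thm:finite}(a), a dense subset of $\Sigma$ consists of $H$-curves of length $2\pi$ that issue from one point. So $\Sigma$ is compact and is mapped into a Pansu sphere. A locally injective continuous map from a closed connected surface to a sphere is a covering, hence a homeomorphism.
\end{proof}

\section{Minimal surfaces}\label{sec:min}

Weak stability implies contact index at most one, so it remains to prove Theorem~\ref{thm:main} for $H=0$. We assume that $\Sigma$ is weakly stable with $H=0$. The theorem is then the combination of the next three lemmas.

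\begin{lemma}\label{lem:unbounded}
Almost every ruling is unbounded.
\end{lemma}
\begin{proof}
Suppose not. By (R4) and Lemma~\ref{lem:test}, $Q(\psi_0^\sharp)<0$ for some $\psi_0\in C_c^\infty(M)$. Then $|\mathcal M(\psi^\sharp)|\le C\|\psi^\sharp\|$ for all $\psi\in C_c^\infty(M)$. Otherwise there would be $\psi_j$ with $\|\psi_j^\sharp\|\to0$ and $\mathcal M(\psi_j^\sharp)=\mathcal M(\psi_0^\sharp)$, and $\psi_0-\psi_j$ would violate weak stability. By Lemma~\ref{lem:local}, the bound holds also for linear combinations of elementary pairs. By duality,
\[
\int\Lambda^2d\tau\le C^2,\qquad\text{where}\quad\Lambda(\tau)=\sup_{0\ne f\in C_c^\infty(I_\tau)}\frac{|\int fh'\,ds|}{\|f'\|_\tau} .
\]
On a half-line, $|h'|$ is bounded below at infinity, and bumps $f=\zeta(s/R)$ show that $\Lambda=\infty$. On a bounded ruling, a bump $f=\zeta(2s/L)\ge0$ supported in $(0,L/2)$ gives $\Lambda^2\ge C^{-1}\kappa L^6$. So almost no ruling is a half-line, and $\int\kappa L^6d\tau<\infty$. By Theorem~\ref{thm:finite}(b), part (c) of that theorem applies. Then \eqref{eq:mink} says that $\Sigma_b$ has zero area, a contradiction.
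\end{proof}

The case without singular points follows the argument of \cite{BSV,NS,GiR}.

\begin{lemma}\label{lem:plane}
If $S=\emptyset$, then $\Sigma$ is a vertical plane.
\end{lemma}
\begin{proof}
In each chart $\rho$ is $C^1$. By Peano's theorem every point is reached by an integral curve of $\nabla\rho$, and such a curve is part of a ray. So the rulings are entire lines, and $e$ is locally Lipschitz by Lemma~\ref{lem:rays}(b). Since $h>0$ on $\R$, we have $b^2\le2q$. By \eqref{eq:bq}, $q\le C\sqrt{1+b^2}$ locally. Hence $b$ is locally bounded, and for $V=\hat w$ formula \eqref{eq:second} reads
\begin{equation}\label{eq:hor}
\mathscr F_V''(0)=\iint\Big(\frac{((\varphi h)')^2}h-h''\varphi^2\Big)ds\,d\tau .
\end{equation}
If $h''>0$, the inner integral is negative for $\varphi=\zeta(s/R)/h$, where $\zeta$ is a cut-off and $R$ is large. Suppose that $h''>0$ on a set of positive measure. Then a single $f\in C_c^\infty(\R)$ makes the inner integral negative on two disjoint compact sets of positive measure in one family. We may assume that $e\cdot v\ge\frac12$ on them for a fixed $v$. Taking $w=\psi_jJv$, with $\psi_j$ from Lemma~\ref{lem:local}, we get two fields with disjoint supports and negative second variation. A combination of them contradicts weak stability.

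So $q=b=0$. By \eqref{eq:bq}, $e$ and $Je\cdot\x$ are constant. By completeness, $\Sigma$ is a whole vertical plane.
\end{proof}

\begin{lemma}\label{lem:graph}
If $S\ne\emptyset$, then $\Sigma$ is an eikonal graph.
\end{lemma}
\begin{proof}
Choose the orientation so that there is $o\in S^+$. Let $\lambda(p)$ be the supremum of the lengths of the pieces of rulings that arrive at $p$, with $\lambda=0$ on $N^+$. By (R3), $\lambda$ is upper semicontinuous. So $U=\{\lambda<\infty\}$ is an open set containing $S^+$. By Lemma~\ref{lem:unbounded}, almost every point of $U$ lies on a half-line, at whose initial point $h$ vanishes. Thus
\begin{equation}\label{eq:lambda}
q\ge0,\qquad\lambda b=1+\tfrac12\lambda^2q\qquad\text{almost everywhere in }U .
\end{equation}
In particular $b\ge1/\lambda$, so the $Z$-component of the unit normal is locally bounded below. Hence $U$ is covered by positive charts with $k=1$ and $P=\x$. In them $|m|=1/b\le\lambda$, so that
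\begin{equation}\label{eq:theta}
|\theta(\dot\gamma)|\le\lambda(\gamma)\,|d\x(\dot\gamma)|\qquad\text{along Lipschitz curves in }U .
\end{equation}
By \eqref{eq:bq}, the absolutely continuous part of $D^2\rho$ is $(q/b)\,Je\otimes Je\ge0$. So the functions $\rho$ are convex. On overlaps they differ locally by constants.

Consider on $U$ the gradient flow $d\x(\dot p)\in-\partial\rho$. We use the following facts about convex functions \cite[Theorems~3.1 and~3.2]{Br}. Trajectories exist locally and are unique, the distance between two of them does not increase, their speed does not increase, and $\rho$ decreases at a rate equal to the squared speed. The initial speed is the least norm in $\partial\rho$.

The trajectory from $p$ runs backwards along its ruling for the time $\lambda(p)$. Afterwards its speed is less than one, because a trajectory of unit speed is a piece of a ruling. It then lies in $S^+$, so it is horizontal by \eqref{eq:theta}. A limit of points of $S^+$ at which $\conv\E$ meets a fixed disc of radius less than one is again in $S^+$. By completeness, trajectories therefore exist in $U$ for all positive times.

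Let $\sigma<1$ be the initial speed at $o$. Suppose that $p$ is joined to $o$ by a curve in $U$ whose projection by $\x$ has length at most $l$. The flow does not increase this length. The increments of $\rho$ around the boundary of the square swept by the curve add up to zero. Hence
\begin{equation}\label{eq:speed}
\int_0^t|\dot p|^2\le\sigma^2t+2l\qquad\text{for all }t>0 .
\end{equation}
In particular $\lambda(p)\le2l/(1-\sigma^2)$. By \eqref{eq:theta}, a curve in $U$ that starts at $o$ and has finite projected length has finite length. So it has a limit $p_*\in\Sigma$.

Suppose that $\lambda(p_*)=\infty$. By (R3), a ruling leaves every point of $\overline U$. As a ruling also arrives at $p_*$, this point lies on a ruling, which is infinite backwards. Let $p_*(t)$ be the backward motion along it. By Lemma~\ref{lem:rays}(b), any trajectory satisfies $|\dot p-\dot p_*|\le C|p-p_*|$ as long as it is close to $p_*(t)$, on bounded time intervals. By Gr\"onwall's lemma, the speeds of the trajectories from the points of our curve tend to one, locally uniformly in time, as these points tend to $p_*$. This contradicts \eqref{eq:speed}. So $p_*\in U$.

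Thus the component $U_0$ of $o$ in $U$ is complete for the flat metric $|d\x|^2$, and $\x:U_0\to\R^2$ is a homeomorphism. It follows that $U_0$ is closed in $\Sigma$. So $\Sigma=U_0$ is the $Z$-graph of a locally Lipschitz function $f$ on $\R^2$, and $\rho$ is a globally defined convex function, not affine. The left-hand side of \eqref{eq:graph} is $m=b^{-1}\nabla\rho$. Since $\Delta\rho=q/b$, equation \eqref{eq:graph} follows from \eqref{eq:lambda}.
\end{proof}

\begin{remark}\label{rem:NS}
The variations used in \cite{NS} are the intrinsic graphs of $f+\eps\varphi$. If a locally Lipschitz $f$ is stationary in that sense, then $e$ is locally Lipschitz and constant along horizontal curves \cite[Theorem~1.2]{NS}. So \eqref{eq:star} holds with $H=0$ and $S=\emptyset$, and the graph has zero mean curvature in our sense. As $Je\cdot(1,0)\ne0$, the proof of Lemma~\ref{lem:plane} works with the fields $\psi_jX$. For these, \eqref{eq:hor} is the second variation $II_f$ of \cite{NS} after an integration by parts. Hence we recover \cite[Theorem~1.1]{NS} under its own hypotheses, and $II_f(\varphi)\ge0$ is needed only when $\int\varphi=0$.
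\end{remark}

\section{The eikonal graphs}\label{sec:ex}

\begin{proposition}\label{prop:ex}
Let $\rho:\R^2\to\R$ be convex and not affine, with $|\nabla\rho|=1$ almost everywhere. Then \eqref{eq:graph} has a locally Lipschitz solution. Its graph minimizes area under compactly supported deformations, and so does every vertical plane.
\end{proposition}
\begin{proof}
By convexity, from every point there issues a half-line along which $\rho$ grows with slope one. So \eqref{eq:max} holds in every disc, with $\mathbf a=0$, and Lemma~\ref{lem:rays} applies. A $1$-Lipschitz function with slope one along a whole line is affine. By compactness, it follows that $\lambda$ is locally bounded.

As in Section~\ref{sec:lag}, parametrize the maximal half-lines by countably many Lipschitz families $\xi(\tau)+sv(\tau)$. The Jacobian $j(s,\tau)$ is the modulus of an affine function of $s$, and $j'=j\,\Delta\rho\ge0$. So $j$ is affine on each half-line. The function $D=\lambda-\frac12\lambda^2\Delta\rho$ then satisfies $Dj=\int_{s-\lambda}^sj$. Hence $0\le D\le\lambda$, and for $g\in C_c^\infty(\R^2)$
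\[
\int D\,\nabla\rho\cdot\nabla g=\iint Dj\,g_s\,ds\,d\tau=-\iint jg\,ds\,d\tau=-\int g .
\]
So the locally bounded field $D\nabla\rho-\frac12\x$ is divergence free, and it equals $J\nabla f$ for a locally Lipschitz $f$. This is \eqref{eq:graph}.

On the graph of $f$ we have $\Omega=D\nabla\rho\,dx\wedge dy$. Let $\rho_\eps$ be mollifications of $\rho$. The forms $\nabla\rho_\eps\cdot\Omega=\theta\wedge d\rho_\eps$ are smooth and closed, and they are bounded by the area form on every surface. On the graph they converge to $dA$. Stokes' theorem gives the minimality. For a vertical plane, use an affine $\rho$.
\end{proof}

The choice $\rho=|\x|$ gives the plane $z=0$, and $\rho=|x|$ gives the paraboloid $z=-xy/2$. More generally, $\rho$ can be the signed distance from the boundary of any convex domain other than the plane or a half-plane. By Theorem~\ref{thm:main}, the locally Lipschitz minimizers of \cite{R,NR} are eikonal graphs.

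\begin{proof}[Proof of Corollary~\ref{cor}]
In cases (ii) and (iii) of Theorem~\ref{thm:main} the rulings have endpoints, near which $b=h'/h$ is unbounded. On a Lipschitz intrinsic graph $b$ is locally bounded, which leaves only case (i). A stable surface is weakly stable with $H=0$, so it minimizes area by Theorem~\ref{thm:main} and Proposition~\ref{prop:ex}.
\end{proof}

\begin{thebibliography}{99}
\bibitem{AD} L. Ambrosio and C. De Lellis, \emph{A note on admissible solutions of 1D scalar conservation laws and 2D Hamilton--Jacobi equations}, J. Hyperbolic Differ. Equ. 1 (2004).
\bibitem{BCS} D. Bao, S.-S. Chern and Z. Shen, \emph{An introduction to Riemann--Finsler geometry}, Springer, 2000.
\bibitem{BdC} J. L. Barbosa and M. do Carmo, \emph{Stability of hypersurfaces with constant mean curvature}, Math. Z. 185 (1984).
\bibitem{BSV} V. Barone Adesi, F. Serra Cassano and D. Vittone, \emph{The Bernstein problem for intrinsic graphs in Heisenberg groups and calibrations}, Calc. Var. Partial Differential Equations 30 (2007).
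\bibitem{Br} H. Brezis, \emph{Op\'erateurs maximaux monotones et semi-groupes de contractions dans les espaces de Hilbert}, North-Holland, 1973.
\bibitem{CS} P. Cannarsa and C. Sinestrari, \emph{Semiconcave functions, Hamilton--Jacobi equations, and optimal control}, Birkh\"auser, 2004.
\bibitem{Ca} P. Castillon, \emph{An inverse spectral problem on surfaces}, Comment. Math. Helv. 81 (2006).
\bibitem{CKL} W.-C. Chen, W.-T. Kao and C.-K. Lien, \emph{Stable rigidity in the Heisenberg groups}, arXiv:2610.03900.
\bibitem{CKL2} W.-C. Chen, W.-T. Kao and C.-K. Lien, \emph{The sharp isoperimetric inequality in the first Heisenberg group}, arXiv:2610.07632.
\bibitem{CHMY} J.-H. Cheng, J.-F. Hwang, A. Malchiodi and P. Yang, \emph{A Codazzi-like equation and the singular set for $C^1$ smooth surfaces in the Heisenberg group}, J. Reine Angew. Math. 671 (2012).
\bibitem{CHY} J.-H. Cheng, J.-F. Hwang and P. Yang, \emph{Existence and uniqueness for $p$-area minimizers in the Heisenberg group}, Math. Ann. 337 (2007).
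\bibitem{EG} L. C. Evans and W. Gangbo, \emph{Differential equations methods for the Monge--Kantorovich mass transfer problem}, Mem. Amer. Math. Soc. 137 (1999).
\bibitem{GaR} M. Galli and M. Ritor\'e, \emph{Area-stationary and stable surfaces of class $C^1$ in the sub-Riemannian Heisenberg group $\HH^1$}, Adv. Math. 285 (2015).
\bibitem{GiR} G. Giovannardi and M. Ritor\'e, \emph{The Bernstein problem for $(X,Y)$-Lipschitz surfaces in three-dimensional sub-Finsler Heisenberg groups}, arXiv:2105.02179.
\bibitem{HRR} A. Hurtado, M. Ritor\'e and C. Rosales, \emph{The classification of complete stable area-stationary surfaces in the Heisenberg group $\HH^1$}, Adv. Math. 224 (2010).
\bibitem{HR1} A. Hurtado and C. Rosales, \emph{Existence, characterization and stability of Pansu spheres in sub-Riemannian 3-space forms}, Calc. Var. Partial Differential Equations 54 (2015).
\bibitem{HR2} A. Hurtado and C. Rosales, \emph{An instability criterion for volume-preserving area-stationary surfaces with singular curves in sub-Riemannian 3-space forms}, Calc. Var. Partial Differential Equations 59 (2020).
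\bibitem{MV} R. Monti and G. Vianello, \emph{Plateau's problem for intrinsic graphs in the Heisenberg group}, arXiv:2507.17714.
\bibitem{NS} S. Nicolussi and F. Serra Cassano, \emph{The Bernstein problem for Lipschitz intrinsic graphs in the Heisenberg group}, Calc. Var. Partial Differential Equations 58 (2019); arXiv:1809.04586.
\bibitem{N} S. Nicolussi Golo, \emph{Some remarks on contact variations in the first Heisenberg group}, Ann. Acad. Sci. Fenn. Math. 43 (2018).
\bibitem{NR} S. Nicolussi Golo and M. Ritor\'e, \emph{Area-minimizing cones in the Heisenberg group $\HH$}, Ann. Fenn. Math. 46 (2021).
\bibitem{NSV} S. Nicolussi Golo, F. Serra Cassano and M. Vedovato, \emph{The Bernstein problem for Sobolev intrinsic graphs in the Heisenberg group}, arXiv:2508.13717.
\bibitem{Po} A. V. Pogorelov, \emph{On the stability of minimal surfaces}, Soviet Math. Dokl. 24 (1981).
\bibitem{R} M. Ritor\'e, \emph{Examples of area-minimizing surfaces in the sub-Riemannian Heisenberg group $\HH^1$ with low regularity}, Calc. Var. Partial Differential Equations 34 (2009).
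\bibitem{RR} M. Ritor\'e and C. Rosales, \emph{Area-stationary surfaces in the Heisenberg group $\HH^1$}, Adv. Math. 219 (2008).
\bibitem{ST} K. Shiohama and M. Tanaka, \emph{Cut loci and distance spheres on Alexandrov surfaces}, S\'emin. Congr. 1, Soc. Math. France, 1996.
\bibitem{dS} A. M. da Silveira, \emph{Stability of complete noncompact surfaces with constant mean curvature}, Math. Ann. 277 (1987).
\bibitem{Y} R. Young, \emph{Area-minimizing ruled graphs and the Bernstein problem in the Heisenberg group}, arXiv:2105.08890.
\end{thebibliography}
\end{document}
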